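\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{dfn}[subsection]{Definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\Sph{\mathbb{S}}
\def\JJ{\mathcal{J}}
\def\KK{\mathcal{K}}
\def\MM{\mathcal{M}}
\def\Pol{\mathrm{Pol}}
\def\St{\mathrm{St}}
\def\Map{\mathrm{Map}}
\def\map{\mathrm{map}}
\def\eps{\varepsilon}
\def\ul{\underline}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[The topological complexity of finding one root]{Twisted double loop spaces and the topological complexity of finding one root}
\author{Claude}
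\date{Autonomous unpublished manuscript}


\begin{abstract}Let $\tau(n)$ be Smale's topological complexity of approximating one root of a complex polynomial of degree $n$. Its value for prime powers is due to Vassiliev. For all other degrees we give explicit lower and upper bounds. They coincide on a set of degrees of density at least $\log 2$, differ by at most $3$ for almost all degrees, and always agree asymptotically up to a factor $4/3$.

In particular, if a composite number $n$ has a prime factor $p>\sqrt{2n}$, then $\tau(n)=p$.\end{abstract}

\maketitle

\section*{Introduction}

Following Smale \cite{Sm}, the topological complexity of an algorithm is the number of its branchings. Let $\tau(n)$ be the number of branchings needed to approximate, with arbitrary prescribed accuracy, one root of a complex polynomial of degree $n$. Vassiliev \cite{Va1}, \cite[Chapter II]{Va2} proved that $\tau(n)\leq n-1$, with equality for prime powers. Since a root of $f^m$ is a root of $f$, it follows that $q(n)-1\leq\tau(n)\leq n-1$, where $q(n)$ is the largest prime power dividing $n$. These are the best published bounds known to us, and they leave $\tau(n)$ undetermined whenever $n$ is not a prime power. We shall see that in all these degrees the lower bound is strict, and we shall find the exact value for the majority of them.

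Call $q=p^a>1$ a \emph{primary factor} of $n$ if $p$ is prime, $q$ divides $n$, and $pq$ does not. Put
\begin{equation}\label{lu}\begin{array}{lll}\ell_n(q)=q,&u_n(q)=q,&\text{if }n<pq,\\[1ex]\ell_n(q)=p^a+p^{a-1}-1,\quad&u_n(q)=(p^a+p^{a-1}+\cdots+1)+2,\quad&\text{if }n>pq.\end{array}\end{equation}
We prove (Theorem \ref{main}) that if $n$ is not a prime power, then
$$\max_q\,\ell_n(q)\;\leq\;\tau(n)\;\leq\;\max_q\,u_n(q),$$
where $q$ runs through the primary factors of $n$. For example $\tau(10)=5$, $\tau(18)=9$ and $13\leq\tau(30030)\leq16$. If $P(n)$ denotes the largest prime factor of $n$, then $\tau(n)=P(n)$ on a set of density $\log2=0.693\dots$, and $P(n)\leq\tau(n)\leq P(n)+3$ on a set of density one. For every cubefree degree the two bounds differ by at most $4$. We do not obtain the exact value in every degree; Remark \ref{open} describes what is left.

Most work since Vassiliev's concerns a related invariant, the Schwarz genus \cite{Sc} of the covering which orders \emph{all} roots of a polynomial without multiple roots. De Concini, Procesi and Salvetti \cite{DPS} showed that this genus is less than $n$ for $n=6$, and Arone \cite{Ar} did so for all $n$ other than prime powers and their doubles; see Chen and Gu \cite{CG} for a recent account. These results deal with the top obstruction to a section. Here the base may be of exponentially larger dimension than the fibre, so that the obstructions are far from the stable range. Multiple roots must be allowed as well.

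Berger \cite{Be} describes double loop spaces by the wreath product $\Theta_2=\Delta\wr\Delta$, which lies between the simplex category and Segal's category $\Gamma$. A polynomial defines a point of a twisted double loop space, an observation which goes back to Segal \cite{Se}. We keep this point in the double loop space instead of stabilising it, and use the double loop structure in two ways. First, the two loop coordinates can be treated one after the other. A James--Hopf invariant in the inner coordinate then replaces the degree $n$ by $\binom nq$, which is prime to $p$. Second, the Fox--Neuwirth cells are indexed, like the cells in \cite{Be}, by level-trees of height $2$, so that $j$ roots contribute only $j-1$ dimensions to any obstruction. We bound the number $j$ of roots which matter at a given stage of the Goodwillie tower by adjoining a variable sphere and applying orthogonal calculus. All obstructions are then detected on the empty set of roots, where they vanish.\vspace{1ex}

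The article has four sections.\vspace{1ex}

Section 1 identifies $\tau(n)+1$ with the least $g$ for which a functor $L_n(X)$ of finite sets maps naturally to the $g$-fold join $X^{*g}$. The cohomology of $L_n$ is studied by means of level-trees.\vspace{1ex}

Section 2 contains the lower bounds. One comes from a cup product, the other from a $\lambda$-operation on measures.\vspace{1ex}

Section 3 constructs natural maps from twisted double loop spaces to the Goodwillie approximations of joins. This is the main step towards the upper bound.\vspace{1ex}

Section 4 assembles the primes, proves the theorem and draws its arithmetical consequences.

\section{Level-trees and labelled polynomials}

In this section the computational problem is translated into homotopy theory. Functors with values in spaces or spectra are regarded as objects of the corresponding $\infty$-category of functors. Thus a \emph{natural map} is a homotopy coherent natural transformation. We write $\Map$ for the space, and $\map$ for the spectrum, of natural maps. Unless another domain is named, functors are defined on non-empty finite sets and are denoted by their value at $X$. For instance, $X^j$ is the functor represented by $\ul j=\{1,\dots,j\}$. If $M$ takes values in abelian groups, we put $H^i(L;M)=\pi_0\Map(L,K(M,i))$.

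Let $\Pol_j\cong\CC^j$ be the space of monic polynomials of degree $j$, and $F_j$ the space of $j$-tuples of distinct complex numbers. The quotient $B_j=F_j/\Sigma_j$ is an open subset of $\Pol_j$. The representation $W_j=\RR^j/\RR$ of $\Sigma_j$ defines a vector bundle over $B_j$ with Euler class $e_j\in H^{j-1}(B_j;\ZZ^\pm)$, where $\ZZ^\pm$ is the sign representation. The following lemma is classical, cf. \cite{Va2}, \cite{BZ}.

\begin{lma}\label{trees}The space $F_j$ is equivariantly homotopy equivalent to a finite free $\Sigma_j$-complex of dimension $j-1$. The class $e_j$ generates $H^{j-1}(B_j;\ZZ^\pm)$, and it is non-zero modulo $p$ if $j$ is a power of the prime $p$.\end{lma}

\begin{proof}The value at $S^2$ of the $\Gamma$-set $\ul k\mapsto\mathbb N^k$ is the infinite symmetric product of $S^2$, which is the union of the spaces $\Pol_j$. By \cite[3.17, 4.10]{Be} it is the realisation of a $\Theta_2$-set. The non-degenerate cells of positive dimension are pruned level-trees of height $2$ with leaves labelled by positive integers, and the dimension of a cell is the number of edges. The vertices of height $1$ are the distinct real parts of the roots, the leaves are the roots, and the labels are their multiplicities.

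The trees with $j$ leaves, all labelled $1$, are the Fox--Neuwirth cells \cite{FN} of $B_j$, cf. \cite{AH}. They correspond to compositions $(j_1,\dots,j_k)$ of $j$ and have dimension $j+k$. The dual complex has dimension $j-1$, and its preimage is an equivariant deformation retract of $F_j$, see \cite{BZ}.

By Poincar\'e duality, $H^{j-1}(B_j;\ZZ^\pm)$ is generated by the cell $(j)$. This cell is the transverse zero set of the section of $W_j$ given by the real parts, so it represents $e_j$. The boundary of $(i,j-i)$ has one term for each shuffle, and the sign of the shuffle cancels against the coefficients. The relations are therefore $\binom jie_j=0$ for $0<i<j$. If $j$ is a power of $p$, all these binomial coefficients are divisible by $p$.\end{proof}

\begin{dfn}For a finite set $X$, let $L_n(X)$ be the space of families $(f_x)_{x\in X}$ of pairwise coprime monic polynomials of total degree $n$. A map of finite sets acts by multiplying the polynomials in each fibre.\end{dfn}

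A point of $L_n(X)$ is thus a polynomial whose distinct roots carry labels in $X$. The product map $L_n(X)\to\Pol_n$ is a local homeomorphism. We write $\iota:F_n\to L_n(\ul n)$ for the map which gives the $i$-th root the label $i$.

\subsection{A finite model}\label{model}
Put
$$Z_j=\{(f,z_1,\dots,z_j)\in\Pol_n\times\CC^j\,|\,f(z_1)=\cdots=f(z_j)=0\}.$$
The projection $Z_1\to\Pol_n$ is the map $\CC^n/\Sigma_{n-1}\to\CC^n/\Sigma_n$. Iterated barycentric subdivisions of an equivariant triangulation of $\CC^n\cup\infty$ descend to arbitrarily fine triangulations of $Z_1\cup\infty$ and $\Pol_n\cup\infty$, cf. \cite[III.1]{Br}. The projection is then simplicial and injective on each simplex, and $\infty$ is a vertex.

Fix such a triangulation. Let $\KK$ be the poset of simplices of $\Pol_n\cup\infty$ other than the vertex $\infty$. Its nerve $|\KK|$ is a compact subset of $\Pol_n$. The dual block $D(\sigma)=|\KK_{\geq\sigma}|$ lies in the open star $\St(\sigma)\subset\Pol_n$. Let $S(\sigma)$ be the set of simplices above $\sigma$; it is contravariant in $\sigma$. The preimage of $\St(\sigma)$ in $Z_1$ is the disjoint union of the open stars of the elements of $S(\sigma)$. Hence each root of a polynomial in $\St(\sigma)$ determines an element of $S(\sigma)$, which we call its \emph{cluster}.

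A labelling $c\in X^{S(\sigma)}$ of the clusters lifts $\St(\sigma)$ to a contractible open subset of $L_n(X)$. Among the pairs $(\sigma,c)$ whose open set contains a given point there is a largest one, namely that for which $\sigma$ carries the underlying polynomial. By \cite[Theorem A.3.1]{Lu} we get a natural equivalence $L_n(X)\simeq\hocolim_{\sigma\in\KK}X^{S(\sigma)}$, and so
\begin{equation}\label{holim}\Map(L_n,A)\simeq\holim_{\sigma}A(S(\sigma)).\end{equation}
A natural map $L_n\to A$ is therefore given by maps $D(\sigma)\to A(S(\sigma))$ which are compatible with passage to faces.

\subsection{Algorithms}
Let $C_n\subset\Pol_n$ be the set of polynomials whose coefficients have modulus at most $1$. An algorithm is a finite rooted tree whose input consists of the real and imaginary parts of the coefficients of $f\in C_n$. An inner node either performs an arithmetic operation, or branches in two according to the sign of a computed number. Each leaf must return a complex number at distance less than $\eps$ from a root of $f$. Let $\tau(n,\eps)$ be the least possible number of branching nodes, and put $\tau(n)=\sup_{\eps>0}\tau(n,\eps)$. The next statement extends the join criterion of Schwarz \cite{Sc} across the discriminant.

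\begin{prp}\label{criterion}We have $\tau(n)<g$ if and only if there is a natural map $L_n\to X^{*g}$.\end{prp}

\begin{proof}Suppose $\tau(n)<g$. After rescaling the roots we may assume $|\KK|\subset C_n$. Choose $\eps$ so small that, for all $\sigma$ and all $f\in D(\sigma)$, roots of $f$ in different clusters are more than $2\eps$ apart. Take an algorithm with at most $g$ leaves. The output of the $i$-th leaf is a rational function. It is defined and correct on an open set $U_i$ containing all inputs which reach this leaf. On $U_i\cap D(\sigma)$ it selects a cluster in a locally constant way. A partition of unity combines these selections into compatible maps $D(\sigma)\to S(\sigma)^{*g}$.

Conversely, suppose there is a natural map, and let $\eps>0$. Take the triangulation so fine that the closed simplices meeting $C_n$ avoid $\infty$, and that $z_1$ varies by less than $\eps/4$ on each simplex above them. The join coordinates give a partition of unity $t_1,\dots,t_g$ on $C_n\subset|\KK|$. On $U_i=\{t_i>0\}$ we get compatible locally constant maps $c_{i,\sigma}:U_i\cap D(\sigma)\to S(\sigma)$.

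For $f\in U_i$, let $\sigma$ be the largest simplex with $f\in D(\sigma)$, and let $z_f$ be the value of $z_1$ at a point of $c_{i,\sigma}(f)$. The simplex $c_{i,\sigma}(f)$ is a face of a simplex above the carrier of $f$, so $z_f$ is within $\eps/4$ of a root of $f$. For $f'$ close to $f$, the simplex selected for $f'$ is a face of the one selected for $f$, so $|z_{f'}-z_f|<\eps/4$. Averaging the $z_f$ by a partition of unity yields a continuous function on $U_i$ which is everywhere within $\eps/2$ of a root.

Choose real polynomials $h_i$ within $\frac1{4g}$ of $t_i-\frac1{2g}$ on $C_n$. The compact sets $\{h_i\geq0\}\subset U_i$ cover $C_n$. On each of them, approximate the function just constructed within $\eps/2$ by a polynomial in the real inputs. Testing the signs of $h_1,\dots,h_{g-1}$ in turn gives an algorithm with $g-1$ branchings.\end{proof}

\begin{prp}\label{cohomology}Let $1\leq j\leq n$.
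\begin{itemize}
\item[(a)]$H^i(L_n;M)=0$ for all $i\geq n$ and all coefficient functors $M$.
\item[(b)]For $\alpha\in H^i(L_n;\ZZ[X^j])$, the coefficient of $(1,\dots,j)$ in $\iota^*\alpha$ lies in the image of the map $H^i(F_j)\to H^i(F_n)$ induced by the first $j$ coordinates.
\item[(c)]There is an isomorphism $H^i(L_n;\bigwedge^j\ZZ[X])\cong H^i(B_j;\ZZ^\pm)$. It is given by restricting to polynomials with $j$ simple roots in the unit disc and $n-j$ fixed simple roots outside, and taking the coefficient of the product of the former.
\end{itemize}\end{prp}

\begin{proof}By (\ref{holim}), the groups $H^*(L_n;M)$ are computed by the cochain complex $\prod_{\sigma_0<\cdots<\sigma_i}M(S(\sigma_0))$. Filter it by $\dim\sigma_0$. Since $\Pol_n$ is an oriented manifold, the pair $(D(\sigma),\partial D(\sigma))$ has the homology of a disc of dimension $2n-\dim\sigma$ modulo its boundary. The usual proof of Poincar\'e duality thus identifies $H^i(L_n;M)$ with the homology in degree $2n-i$ of the chain complex $\bigoplus_{\sigma\in\KK}M(S(\sigma))$. This identification is cap product with the fundamental class. On the open set $B_n$ it restricts to Poincar\'e duality with local coefficients.

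For $M=\ZZ[X^j]$, with any $j\geq1$, this chain complex computes the Borel--Moore homology of $Z_j$. Stratify $Z_j$ according to the equalities among $z_1,\dots,z_j$. Each stratum is a complex $n$-manifold $F_k\times\Pol_{n-k}$ with $1\leq k\leq n$. Its Borel--Moore homology in degree $2n-i$ is $H^i(F_k)$, which vanishes for $i\geq n$ by Lemma \ref{trees}. This proves (a) for the functors $\ZZ[X^j]$, hence for their direct sums. Every $M$ is a quotient of such a sum, with kernel $M'$ say, and then $H^i(L_n;M)$ embeds in $H^{i+1}(L_n;M')$ for $i\geq n$. Since all cohomology vanishes above degree $2n$, (a) follows by descending induction.

The coefficient in (b) is obtained by restricting a Borel--Moore class on $Z_j$ to the open subset $F_n/\Sigma_{n-j}$, dualising, and lifting to $F_n$. This restriction factors through the open stratum $F_j\times\Pol_{n-j}$, whence (b). Finally, for $M=\bigwedge^j\ZZ[X]$ the chain complex computes the Borel--Moore homology of the manifold $B_j\times\Pol_{n-j}$ with coefficients $\ZZ^\pm$, whence (c).\end{proof}

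\section{Two unstable obstructions}

Vassiliev's lower bound reflects the non-vanishing of the Euler class $e_q$. Both improvements below come from the interaction of two disjoint sets of roots.

\begin{prp}\label{cup}If $q>1$ is a prime power and $n=mq$ with $m\geq2$, then there is no natural map $L_n\to X^{*q}$.\end{prp}

\begin{proof}Suppose $s$ is such a map. Each $x\in X^q$ determines a top simplex of $X^{*q}$, with dual cocycle $\kappa_x$. The classes $\alpha_x=s^*\kappa_x\in H^{q-1}(L_n(X))$ are the coefficients of a class in $H^{q-1}(L_n;\ZZ[X^q])$. For $h:X\to X'$ they satisfy
\begin{equation}\label{sum}L_n(h)^*\alpha_{x'}=\sum_{h(x)=x'}\alpha_x.\end{equation}
All products $\alpha_x\alpha_y$ vanish, because $X^{*q}$ has dimension $q-1$.

By Proposition \ref{cohomology}(b) and symmetry, there is a class $\beta\in H^{q-1}(F_q)$ such that $\iota^*\alpha_x=\mathrm{pr}_x^*\beta$ for every injective $x:\ul q\to\ul n$. Choose injections $x,y$ with disjoint images. The projection $(\mathrm{pr}_x,\mathrm{pr}_y):F_n\to F_q\times F_q$ has a homotopy section, so $\beta\times\beta=0$. Since $H^*(F_q)$ is free abelian, $\beta=0$.

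Consider the equivariant map $\mu:F_q\to L_n(\ul q)$ given by $f_i=(z-z_i)^m$, and choose $h:\ul n\to\ul q$ with fibres of size $m$. Splitting each multiple root into $m$ nearby simple roots shows that $\mu$ factors up to homotopy through $L_n(h)\circ\iota$. Every $x$ with $h(x)=(1,\dots,q)$ is injective. Hence $\mu^*\alpha_{(1,\dots,q)}=0$ by (\ref{sum}).

On the other hand, compose $s\mu$ with the map $\ul q^{*q}\to\Delta^{q-1}$ which forms convex combinations of vertices. The result is a section of the disc bundle of $W_q$ over $B_q$, so it pulls the Thom class back to $e_q$. The simplices of $\ul q^{*q}$ which map onto $\Delta^{q-1}$ form the free orbit of $(1,\dots,q)$. The pullback of the Thom class to $\ul q^{*q}$ is therefore the transfer of $\kappa_{(1,\dots,q)}$. Thus $e_q$ is the transfer of $\mu^*\alpha_{(1,\dots,q)}=0$, contrary to Lemma \ref{trees}.\end{proof}

\subsection{Measures}
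Let $\MM(X)$ be the one-point compactification of the space $[0,\infty)^X$ of measures on $X$. Let $\MM_k(X)$ be the subspace consisting of $\infty$ and the measures with at most $k$ atoms. Denote by $R_k(X)$ the free topological abelian group on $\MM_k(X)$, with $[\infty]=0$. Addition of measures gives products $R_k\times R_l\to R_{k+l}$, and the class of the zero measure is the unit of $R_0=\ZZ$. The formula
$$\sum_{j\geq0}\lambda^j\Big(\sum_ic_i[\mu_i]\Big)\,y^j=\prod_i(1+[\mu_i]\,y)^{c_i}$$
defines continuous natural maps $\lambda^j:R_k\to R_{jk}$. On $R_0$ they are the binomial coefficients. For an integer-valued polynomial $\phi(x)=\sum_{j=1}^gc_j\binom xj$, we also write $\phi$ for the map $\sum c_j\lambda^j:R_1\to R_g$.

A point $(f_x)$ of $L_n(X)$ determines, naturally in $X$, a path from $0$ to $n$ in $R_1(X)$:
$$\omega(t)=\sum_{x\in X}\deg(f_x)\,[t\delta_x],\qquad t\text{ decreasing from }\infty\text{ to }0.$$

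\begin{lma}\label{paths}Let $g\leq n$. Every path in $\Map(L_n,R_g)$ from $0$ to an integer is homotopic, with fixed ends, to $\phi(\omega)$ for some $\phi$ as above.\end{lma}

\begin{proof}Let $G_j$ be the abelian group $\pi_1(\Map(L_n,R_j),\ZZ)$. By (\ref{holim}) we have $\Map(L_n,R_0)=\ZZ$, so $G_0=0$. The quotient $\MM_j/\MM_{j-1}$ is a wedge of $j$-spheres, one for each $j$-element subset $J$ of $X$, and permutations of $J$ act on that sphere by permuting coordinates. By the Dold--Thom theorem $R_j/R_{j-1}=K(\bigwedge^j\ZZ[X],j)$. Proposition \ref{cohomology}(c) now gives an exact sequence
$$G_{j-1}\to G_j\to H^{j-1}(B_j;\ZZ^\pm).$$
If $J$ consists of $j$ simple roots, the $J$-component of $\lambda^j\omega$ is $t\mapsto[t\sum_{x\in J}\delta_x]$. This is the compactification of the diagonal $\RR\subset\RR^J$, and it represents $\pm e_j$. By Lemma \ref{trees} and induction, $G_g$ is generated by $\lambda^1\omega,\dots,\lambda^g\omega$.\end{proof}

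\begin{prp}\label{lambda}Let $q=p^a$ be a primary factor of $n$ with $n>pq$. If there is a natural map $L_n\to X^{*g}$, then $g\geq p^a+p^{a-1}$.\end{prp}

\begin{proof}Suppose $g<q+q/p$, and put $k=pq+q-1$, so that $pg\leq k$. A point of $X^{*g}$ defines a probability measure $\mu$ with at most $g$ atoms, and hence a path $[t\mu]$ from $0$ to $1$ in $R_g(X)$. By Lemma \ref{paths}, the resulting path in $\Map(L_n,R_g)$ is homotopic to $\phi(\omega)$, where $\deg\phi\leq g$ and $\phi(n)=1$. Since $\lambda^p[t\mu]=0$, the loop $\lambda^p\phi(\omega)$ is null-homotopic in $\Map(L_n,R_k)$.

We evaluate this loop on $X=X'\sqcup X''$, where $|X'|=pq$ and $|X''|=q$. Put $H=\Sigma_{pq}\times\Sigma_q$. There is an $H$-map $F_{pq}\times F_q\to L_n(X)$ which places $pq$ simple roots in one disc, and $q$ roots of multiplicity $n/q-p$ in another. Since $k=|X|-1$, the space $\MM_k(X)$ is the compactified boundary of the orthant. Projection along the diagonal identifies it with the one-point compactification of
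$$\RR^X/\RR\cong\RR\oplus W_{pq}\oplus W_q.$$
Hence a loop in $R_k(X)^H$ defines a class in $H^{k-1}(B_{pq}\times B_q;\ZZ^\pm)$. For our loop this class is zero.

Write $\omega=\omega'+\omega''$ according to the decomposition of $X$. In $R_1(X)^H$ this path is homotopic to $\omega'$ followed by $pq+\omega''$. So our loop is homotopic to a path from $0$ to the integer $c=\binom{\phi(pq)}p$ in $R_k(X')^H$, followed by a path from $c$ to $0$ in $R_k(X'')^H$. Both spaces are contractible. Indeed, $\MM_k(X')=\MM(X')$ contracts equivariantly to $\infty$ by adding multiples of the uniform measure $\nu'$, and likewise for $X''$. The loop is therefore homotopic to $c$ times the loop formed by the rays $[t\nu']$ and $[t\nu'']$. These rays make up the compactified summand $\RR$ above, whose class is the Euler class $\pm e_{pq}\times e_q$. By Lemma \ref{trees} the latter is non-zero modulo $p$. We conclude that $p$ divides $c$.

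Now write $\phi(x)=\sum_{j=1}^gc_j\binom xj$. As $g<2q$, no index other than $q$ is divisible by $q$. If $q\nmid j$, the identity $\binom xj=\frac xj\binom{x-1}{j-1}$ shows that $p$ divides $\binom nj$ and that $p^2$ divides $\binom{pq}j$. Thus $\phi(n)=1$ forces $g\geq q$ and $p\nmid c_q$. Since $\binom{pq}q$ is divisible by $p$ exactly once, so is $\phi(pq)$. By Lucas' theorem $c\equiv\phi(pq)/p\not\equiv0$ modulo $p$, a contradiction.\end{proof}

\begin{rmk}The number $p^a+p^{a-1}$ also appears in work of Clauwens \cite{Cl}, as the nilpotence degree of $p^a$-torsion elements in $\lambda$-rings. His theorem is not used here.\end{rmk}

\section{Desuspension of twisted double loop spaces}

The spaces in this section are unbased and may be empty. For a space $Y$, let $TY$ be the cofibre of $Y_+\to S^0$, that is, the unreduced suspension based at one pole. Call the other pole $o$. There is a natural equivalence $T(Y*Y')\simeq TY\wedge TY'$ under $S^0$. We put $\bar Y=\Sigma^{-1}\Sigma^\infty TY$. This is the fibre of $\Sigma^\infty_+Y\to\Sph$; in particular $\bar\emptyset=\Sph^{-1}$.

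\begin{dfn}For $u\geq1$, let $Q^2_u(Y)$ (resp. $Q^\infty_u(Y)$) be the space of paths from the base point to the $u$-th power of $o$ in $\Omega\Sigma TY$ (resp. in $\Omega^\infty\Sigma^\infty TY$).\end{dfn}

Equivalently, $Q^2_u(Y)$ is the space of maps $D^2\to S^1*Y$ which restrict to $z\mapsto z^u$ on the boundary circle, and $Q_u^\infty(Y)$ is the homotopy fibre of $\Omega^\infty\Sigma_+^\infty Y\to\Omega^\infty\Sph$ over $u$. Stabilisation gives a natural map $Q^2_u\to Q^\infty_u$. A base point of $Y$ joins the two poles of $TY$ by a path. Hence on based spaces $Q^d_u(Y)$ is naturally equivalent to $\Omega^d\Sigma^dY$, for $d=2,\infty$.

\begin{lma}\label{scan}For $1\leq q\leq n$ and $u=\binom nq$, there is a natural map $L_n\to Q^2_u(X^{*q})$.\end{lma}

\begin{proof}Choose $\delta>0$ such that $f-c\in\St(\sigma)$ whenever $f\in D(\sigma)$ and $c$ is a constant with $|c|<\delta$. If $f\in D(\sigma)$ and $|f(z)|<\delta$, then $z$ is a root of $f-f(z)$ and has a cluster $x\in S(\sigma)$. Define
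$$\CC\to S^1*S(\sigma),\qquad z\mapsto t\cdot\frac{f(z)}{|f(z)|}+(1-t)\cdot x,\qquad t=\min(1,|f(z)|/\delta).$$
This map extends to the circle at infinity by the $n$-th power map. It is continuous in $f$ and compatible with faces. By (\ref{holim}) we obtain $L_n\to Q^2_n(X)$.

For non-empty $X$ the space $TX$ is connected, so the inner loop space $\Omega\Sigma TX$ may be replaced by the James construction $J(TX)$, see \cite{Ja}. The James--Hopf map $J(TX)\to J((TX)^{\wedge q})$ sends a word to the lexicographically ordered product of its subsequences of length $q$. It is natural, and takes $o^n$ to $(o\wedge\cdots\wedge o)^u$. On paths it induces $Q^2_n(X)\to Q^2_u(X^{*q})$.\end{proof}

\subsection{Calculus of functors}\label{calculus}
We need four known facts. For Goodwillie calculus on unbased spaces we refer to \cite{Go} and \cite[\S6.1.2]{Lu}. In particular, the Taylor tower of a reduced functor consists of principal fibrations, and a homogeneous functor is determined by its restriction to based spaces.\vspace{1ex}

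(C1) Let $\Lambda$ be a subring of $\QQ$, and let $(P^\Lambda_w)_{w\geq0}$ be the Taylor tower of $\Lambda$-localisation. Then $P_0^\Lambda=*$, and $P_w^\Lambda$ is the homotopy fibre of a natural map $P_{w-1}^\Lambda\to\Omega^\infty\Sigma D_w$, where
$$D_w(Y)=(\partial_w\wedge\bar Y^{\wedge w})_{h\Sigma_w}\otimes\Lambda$$
and $\partial_w$ is a wedge of spheres of dimension $1-w$ \cite{Jo}, \cite{AM}. If $\bar Y$ has no homotopy below degree $m$, then $D_w(Y)$ has none below degree $w(m-1)+1$. For simply connected $Y$ the tower converges to $Y_\Lambda$.\vspace{1ex}

(C2) If $w$ is not one of $1,p,p^2,\dots$, then $D_w$ of an odd-dimensional sphere is trivial at $p$ (Arone and Mahowald \cite{AM}). Twice the permutation representation of $\Sigma_w$ is orientable. So by the Thom isomorphism $D_w(\emptyset)$ is trivial at $p$ as well.\vspace{1ex}

(C3) Put $M(Y)=\Sigma^\infty_+Q^d_u(Y)$, and let $(M_k)_{k\geq0}$ be its Taylor tower. By Snaith's splitting \cite{Sn}, the $j$-th layer is $F_{j+}\wedge_{\Sigma_j}\bar Y^{\wedge j}$ for $d=2$, and $(\bar Y^{\wedge j})_{h\Sigma_j}$ for $d=\infty$; here $M_0=\Sph$. If $Y$ is $(m-1)$-connected with $m\geq2$, then $M(Y)\to M_k(Y)$ is $(k+1)m$-connected.\vspace{1ex}

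(C4) Let $\JJ$ be the topological category of finite-dimensional euclidean spaces and linear isometric embeddings. Write $lV=\RR^l\otimes V$, with unit sphere $S(lV)$ and one-point compactification $S^{lV}$. For any spectrum $E$ with $O(m)$-action, the functor $V\mapsto(E\wedge S^{mV})_{hO(m)}$ is polynomial of degree at most $m$. A map of functors which is $((m+1)\dim V-\mathrm{const})$-connected for all large $V$ induces an equivalence on natural maps into any such polynomial functor (Weiss \cite[Example 5.7, \S6 and Erratum]{We}).\vspace{1ex}

We also use a cell structure on the functor $S^{lV}$, cf. \cite[\S4]{We}. Filter $lV=\mathrm{Hom}(\RR^l,V)$ by rank. By polar decomposition, a map of rank $\rho$ consists of a $\rho$-plane $U\subset\RR^l$, a positive definite form on $U$, and a point of $\JJ(U,V)$. Choose cell structures on the Grassmannians. Then $S^{lV}$ is obtained from the constant functor $S^0$ by attaching finitely many cells $\JJ(\RR^\rho,V)\times D^i$ with $\rho\geq1$ and
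\begin{equation}\label{rank}i\leq\rho(l-\rho)+\rho(\rho+1)/2\leq\rho l.\end{equation}

\begin{lma}\label{empty}Let $p\nmid u$. The spectrum $M_k(\emptyset)$ is finite and trivial at $p$ if $d=2$ and $p\nmid k$, and also if $d=\infty$ and $k=1$.\end{lma}

\begin{proof}Finiteness follows from (C3) and Lemma \ref{trees}. The map $Q^d_u(Y)\to\Omega^\infty\Sigma^\infty_+Y$ has an adjoint $M(Y)\to\Sigma^\infty_+Y$, whose composite with $\Sigma^\infty_+Y\to\Sph$ is $u$ times the augmentation. Using the diagonal of $Q^d_u(Y)$, we factor $u$ times the map $M\to M_{k-1}$ as
$$M(Y)\to M(Y)\wedge M(Y)\to M_{k-1}(Y)\wedge Y_+\to M_{k-1}(Y).$$
The third functor is $k$-excisive, so $u$ times the map $M_k\to M_{k-1}$ also factors through it. It vanishes at $Y=\emptyset$. Hence $M_k(\emptyset)\to M_{k-1}(\emptyset)$ is zero in homology modulo $p$, for all $k\geq1$.

Let $m_k$ and $d_k$ be the total dimensions of the homology modulo $p$ of $M_k(\emptyset)$ and of the $k$-th layer at $\emptyset$. We have shown that $d_k=m_k+m_{k-1}$. Since $d_1=m_0=1$, we get $m_1=0$ in both cases.

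For $d=2$, the number $d_k$ is the dimension of $H_*(B_k;\FF_p^\pm)$, which is the part of weight $k$ in $H_*(\Omega^2S^3;\FF_p)$. For odd $p$, this algebra is the tensor product of an exterior algebra on one generator of weight $1$ with an algebra concentrated in weights divisible by $p$. For $p=2$ it is polynomial, with one generator in each weight $2^i$, $i\geq0$; see \cite{Co}. In either case $\sum d_ky^k=(1+y)\psi(y^p)$ for a power series $\psi$. It follows that $\sum m_ky^k=\psi(y^p)$.\end{proof}

\begin{prp}\label{desuspension}Let $q,u,N\geq1$ and $g\geq3$, and assume one of the following:
\begin{itemize}
\item[(i)]$d=2$, $\Lambda=\ZZ_{(p)}$, $p\nmid u$ and $g\geq\frac{pq}{p-1}+2$;
\item[(ii)]$d=2$, $\Lambda=\ZZ[1/u]$ and $g\geq2q+2$;
\item[(iii)]$d=\infty$, $\Lambda=\ZZ_{(p)}$, $p\nmid u$, $g\geq q+1$ and $N<p$.
\end{itemize}
Then there is a natural map $Q^d_u(X^{*q})\to P^\Lambda_N(X^{*g})$. It can be chosen so that its pullback to $Q^d_u(X^{*q})\times X$ is homotopic to the map induced by the inclusion of $X$ as the first factor of $X^{*g}$.\end{prp}

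\begin{proof}\emph{Step 1: choice of a slope.} Take a rational number $r$ slightly less than $p/(p-1)$ in case (i), slightly less than $2$ in case (ii), and slightly greater than $1$ in case (iii). Then $wr$ is not an integer for $1\leq w\leq N$. Put $k=k(w)=\lfloor wr\rfloor$. In case (i) we have $k(p^i)=p^i+\cdots+p+1$, in case (ii) $k(w)=2w-1$, and in case (iii) $k(w)=w$. By (C2) and Lemma \ref{empty}, at each prime which is not invertible in $\Lambda$, either $D_w(\emptyset)$ or $M_k(\emptyset)$ is trivial. Since $M_k(\emptyset)$ is finite for $d=2$, we get in all three cases
\begin{equation}\label{zero}\map(M_k(\emptyset),D_w(\emptyset))\simeq0\qquad(1\leq w\leq N).\end{equation}
Write $r=c/b$ with positive integers $b,c$ so large that
\begin{equation}\label{slope}kb+2w\leq wc<(k+1)b\qquad(1\leq w\leq N).\end{equation}

From now on we work with functors of pairs $(X,V)$, where $X$ is any finite set, \emph{possibly empty}, and $V$ belongs to $\JJ$. Put
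$$Y=X^{*q}*S(bV),\qquad A=X^{*g}*S(cV).$$
We claim that for $1\leq w\leq N$ the spectra
$$\map(M(Y),D_w(A))\quad\text{and}\quad\map(M(Y)\wedge X_+,D_w(A))$$
have homotopy in positive degrees only. By (C1), the obstruction to lifting a natural map from $P^\Lambda_{w-1}(A)$ to $P^\Lambda_w(A)$ lies in $\pi_{-1}$ of such a spectrum, and two lifts differ by an element of $\pi_0$. The claim therefore implies that a natural map $Q^d_u(Y)\to P^\Lambda_N(A)$ exists, and that any two natural maps $Q^d_u(Y)\times X\to P^\Lambda_N(A)$ are homotopic. Setting $V=0$ then gives the proposition.

\emph{Step 2: truncation of the source.} For fixed $X$, the functor
$$D_w(A)=(\partial_w\wedge\overline{X^{*g}}{}^{\wedge w}\wedge S^{wcV})_{h\Sigma_w}\otimes\Lambda$$
has the form considered in (C4), with $m=wc$, by induction along $\Sigma_w\to O(wc)$. By (C3), the map $M(Y)\to M_k(Y)$ is $(k+1)(b\dim V-1)$-connected for large $V$. By (\ref{slope}) we have $(k+1)b\geq wc+1$. Natural maps in $(X,V)$ are an end, over finite sets, of natural maps in $V$. So (C4) allows us to replace $M$ by $M_k$ in the claim.

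\emph{Step 3: the cells of the truncation.} For $d=2$, Lemma \ref{trees} and (C3) show that $M_k(Y)$ is a finite extension of the constant functor $\Sph$ and of functors
$$\Sigma^i\bar Y^{\wedge j}=\Sigma^{i-j}\Sigma^\infty(TX)^{\wedge jq}\wedge S^{jbV},\qquad0\leq i<j\leq k.$$
In case (iii) we have $k<p$. After localisation at $p$, which does not affect the claim, the $j$-th layer is then a retract of the displayed functor with $i=0$. In all cases
\begin{equation}\label{dim}i-j+jq\leq w(g-2).\end{equation}
Indeed, the left hand side is at most $kq\leq wrq$ in cases (i) and (ii), and at most $w(q-1)$ in case (iii).

The functor $TX$ is obtained from $S^0$ by attaching $X\times D^1$. Hence $\Sigma^i\bar Y^{\wedge j}$ has finitely many cells, each represented by an object $(\ul s,\RR^\rho)$ with $0\leq s\leq jq$. By (\ref{rank}), such a cell has dimension at most $i-j+s+\rho kb$. There is exactly one cell with $s=\rho=0$. It is the constant functor given by the value at the initial object $(\emptyset,0)$. For the other cells we compare dimensions with (C1).
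\begin{itemize}
\item If $s>0$, the cell has dimension at most $w(g-2)+\rho kb$ by (\ref{dim}). The value of $D_w(A)$ at $(\ul s,\RR^\rho)$ has no homotopy below degree $w(g-2)+1+\rho wc$.
\item If $s=0$ and $\rho>0$, the cell has dimension at most $\rho kb$. The value of $D_w(A)$ has no homotopy below degree $\rho wc-2w+1$, which exceeds $\rho kb$ by (\ref{slope}).
\end{itemize}
By the Yoneda lemma, the spectrum of natural maps from any non-constant cell to $D_w(A)$ has homotopy in positive degrees only. This property is preserved by extensions and retracts. It thus holds for the fibre of the evaluation map
$$\map(M_k(Y),D_w(A))\to\map(M_k(\emptyset),D_w(\emptyset)).$$
The target is zero by (\ref{zero}), which proves the first half of the claim. Smashing with $X_+$ replaces $s$ by $s+1$ without changing the dimension of a cell. Then every cell, including those which were constant, satisfies the first estimate. This proves the second half.\end{proof}

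\section{The topological complexity of one root}

Proposition \ref{desuspension} provides solutions at the various primes by unrelated constructions. The next lemma will show that they agree rationally.

\begin{lma}\label{rational}Let $g\geq3$. Two natural maps $L_n\to P^\QQ_w(X^{*g})$ are homotopic if their pullbacks to $L_n\times X$ are.\end{lma}

\begin{proof}Write $E=P^\QQ_w(X^{*g})$. Let $\tilde L_n(X)\subset\CC^n\times X^n$ consist of the pairs $(z,x)$ for which $z_i=z_j$ implies $x_i=x_j$. Then $L_n=\tilde L_n/\Sigma_n$, and the quotient map factors through $L_n\times X$ by means of $x_1$. The map $(\tilde L_n)_{h\Sigma_n}\to L_n$ is objectwise a rational homology equivalence, and the values of $E$ are simply connected rational spaces. Hence
$$\Map(L_n,E)\simeq\Map(\tilde L_n,E)^{h\Sigma_n}.$$
By (C1), the space $\Map(\tilde L_n,E)$ is a finite tower of principal fibrations whose fibres are infinite loop spaces of rational spectra. Its components are therefore nilpotent and rational. The cohomology of a finite group with coefficients in their homotopy groups is trivial in positive degrees; for $\pi_1$, use the lower central series. So the homotopy fixed point space of each invariant component is connected, and $\pi_0\Map(L_n,E)\to\pi_0\Map(\tilde L_n,E)$ is injective.\end{proof}

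\begin{thm}\label{main}Let $n>1$ be an integer which is not a prime power, and define $\ell_n$ and $u_n$ by (\ref{lu}). Then
$$\max_q\,\ell_n(q)\leq\tau(n)\leq\max_q\,u_n(q),$$
where $q$ runs through the primary factors of $n$.\end{thm}

\begin{proof}The lower bound follows from Propositions \ref{criterion}, \ref{cup} and \ref{lambda}. For the upper bound put $g=1+\max_qu_n(q)$ and $A=X^{*g}$. Some primary factor is at least $3$, so $g\geq4$. By Proposition \ref{criterion} we have to find a natural map $L_n\to A$.

Call $N$ \emph{large} if $(N+1)(g-2)+1\geq n$. The values of $A$ are $(g-2)$-connected. For large $N$, (C1) shows that $A_\Lambda\to P^\Lambda_N(A)$ is objectwise a map of simply connected spaces whose fibre has no homotopy below degree $n$. The homotopy groups of this fibre are functors of $X$. By Proposition \ref{cohomology}(a), all obstructions to the existence and uniqueness of lifts through the Moore--Postnikov tower vanish. Thus
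\begin{equation}\label{large}\pi_0\Map(L_n,A_\Lambda)\cong\pi_0\Map(L_n,P^\Lambda_N(A))\qquad\text{for large }N.\end{equation}

Let $q=p^a$ be a primary factor, and put $\Lambda=\ZZ_{(p)}$ and $u=\binom nq$. By Lucas' theorem $p\nmid u$. If $n>pq$, then
$$g\geq(p^a+\cdots+p+1)+3\geq\frac{pq}{p-1}+2,$$
so case (i) of Proposition \ref{desuspension} applies, with any large $N$. If $n<pq$, then $g\geq q+1$ and $n\leq(p-1)q\leq p(q-1)$. So $N=p-1$ is large, and case (iii) applies. For $\Lambda=\ZZ[1/n]$ we use case (ii), with $q=1$, $u=n$ and any large $N$.

For each of these finitely many rings, Lemma \ref{scan}, Proposition \ref{desuspension} and (\ref{large}) give a natural map $s_\Lambda:L_n\to A_\Lambda$. Let $N$ be the least of the large numbers used. The images of the $s_\Lambda$ in $P^\QQ_N(A)$ become homotopic on $L_n\times X$, since there each is homotopic to the map induced by $X\subset X^{*g}$. By Lemma \ref{rational} and (\ref{large}), the rationalisations $L_n\to A_\QQ$ of the $s_\Lambda$ are all homotopic.

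Our rings correspond to a partition of the set of primes, and the values of $A$ are simply connected finite complexes. Therefore $A$ is the homotopy fibre product of the $A_\Lambda$ over $A_\QQ$. The maps $s_\Lambda$ thus combine to a natural map $L_n\to A$.\end{proof}

\subsection{Arithmetical consequences}
Recall that $P(n)$ is the largest prime, and $q(n)$ the largest prime power, dividing $n$. Write $\ell(n)=\max_q\ell_n(q)$.

\begin{cor}\label{values}Let $n>1$ be an integer which is not a prime power.
\begin{itemize}
\item[(a)]We have $q(n)\leq\ell(n)\leq\tau(n)\leq\frac43\ell(n)+3$.
\item[(b)]If $n=mp^a$ with $1<m<p$ and $2m<p^a$, then $\tau(n)=p^a$.
\item[(c)]If every primary factor of $n$ is prime or less than $P(n)/2$, then $P(n)\leq\tau(n)\leq P(n)+3$.
\item[(d)]If $n$ is cubefree, then $\ell(n)\leq\tau(n)\leq\ell(n)+4$.
\end{itemize}\end{cor}

\begin{proof}For every primary factor, $q\leq\ell_n(q)\leq u_n(q)\leq2q+1$. If $n>pq$, then
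$$u_n(q)<\frac{pq}{p-1}+2\leq\frac43(\ell_n(q)+1)+2,$$
whence $3u_n(q)\leq4\ell_n(q)+9$. Moreover, $u_n(q)-\ell_n(q)$ is then $3$ for $q=p$ and $4$ for $q=p^2$, and $\ell_n(p)=p$. All four statements follow from these estimates and Theorem \ref{main}.\end{proof}

\begin{cor}The equality $\tau(n)=P(n)$ holds on a set of density $\log2$, and the inequalities $P(n)\leq\tau(n)\leq P(n)+3$ hold on a set of density one. Moreover,
$$\liminf_{n\to\infty}\frac{\tau(n)}{\log n}=1.$$\end{cor}

\begin{proof}Corollary \ref{values}(b) applies to every composite $n$ with $P(n)>\sqrt{2n}$. By Dickman's theorem \cite{Di} these integers have density $\log2$.

For fixed $y$, the integers with $P(n)\leq2y$ have density zero. Those divisible by some $p^a\geq y$ with $a\geq2$ have upper density at most the sum of these $p^{-a}$, which tends to zero as $y$ grows. Prime powers have density zero too. So Corollary \ref{values}(c) applies to almost all $n$.

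Finally, $n$ divides the least common multiple of $1,\dots,q(n)$. The prime number theorem gives $\tau(n)\geq q(n)-1\geq(1+o(1))\log n$. If $n$ is the product of all primes up to $y$, then $\log n\sim y$, and $\tau(n)\leq y+3$ by Corollary \ref{values}(c).\end{proof}

\begin{rmk}\label{open}Two gaps remain, both for primary factors with $n>pq$. One is the additive constant, which comes from the dimension count in Step 3 of Proposition \ref{desuspension}. The other consists of the terms $p^{a-2}+\cdots+p$ of $u_n(p^a)$, present only for $a\geq3$. They are the price of avoiding the obstructions in the layers $D_{p^2},D_{p^3},\dots$. Proposition \ref{lambda} shows that the corresponding term $p^{a-1}$ for the layer $D_p$ is necessary. We do not know whether the later terms are.\end{rmk}

\end{document}
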